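\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Zoll metrics, Lagrangian spheres and optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A Zoll metric on $S^2$ determines a Lagrangian sphere in the affine quadric surface. LeBrun and Mason showed that the metric can be constructed from the sphere when the latter satisfies an open condition called docility. We show that the docile Lagrangian spheres are exactly the graphs of the optimal transport maps from an area form to itself for the cost $-\log|x-y|$. On the existence side, this attaches a canonical Zoll metric to every Riemannian metric on $S^2$. On the uniqueness side, it shows that the space of docile Lagrangian spheres is contractible, so that every docile Zoll metric can be deformed to the round one through Zoll metrics. For an arbitrary Zoll metric we prove that the sphere is isotopic to the standard one through totally real Lagrangian spheres. Whether the space of all Zoll metrics is connected is not decided here.
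\end{abstract}

\tableofcontents

\section{Introduction}

A Riemannian metric on $S^2$ is called Zoll if all of its geodesics are simple closed curves of the same length. Such metrics come in families of infinite dimension, and it is an old question whether each of them can be deformed to the round metric through Zoll metrics. The answer is yes for the surfaces of revolution going back to Zoll, which are parametrized by a convex set of functions (\cite[Chapter 4]{Besse}). Guillemin constructed in \cite{Guillemin} a Zoll deformation of the round metric tangent to any odd conformal variation. For Zoll Finsler metrics on the projective plane, Sabourau \cite{Sabourau} found a deformation retraction onto the round metric.

LeBrun and Mason \cite{LM1} related the question to Lagrangian surfaces. Let $S=\CC P^1$, let $\Delta\subset S\times S$ be the diagonal, and put
$$X=(S\times S)\setminus\Delta,\qquad \Upsilon=\frac{2i\,dz\wedge dw}{(z-w)^2},\qquad \rho(z,w)=(w,z).$$
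In this paper all metrics, forms and maps are $C^\infty$ unless stated otherwise, spaces of them carry the $C^\infty$ topology, and ``Lagrangian'' refers to $\im\Upsilon$ unless another form is named.

\begin{definition}\label{def}
An embedded sphere $N\subset X$ is \textit{positive} if $\rho(N)=N$, $\im\Upsilon|_N=0$, and $\re\Upsilon|_N$ vanishes nowhere. It is \textit{docile} if in addition it is the graph of a diffeomorphism of $S$.
\end{definition}

The first term follows Solomon \cite{Solomon}, and the second is from \cite{LM2}. Docile spheres are the graphs $N_\varphi$ of the elements of
$$\DD=\{\varphi:S\to S\mid \varphi^2=id,\ \varphi \text{ has no fixed point},\ \im\Upsilon|_{N_\varphi}=0\}.$$
The antipodal map $A$ belongs to $\DD$.

By \cite{LM1}, the space of oriented geodesics of any Zoll metric embeds in $X$ as a positive sphere, its \textit{twistor sphere}, and the metrics near the round one correspond to the positive spheres near $N_A$. (That paper works with $N/\rho\cong\RR P^2$ in $(S\times S)/\rho=\CC P^2$.) In \cite{LM2} the inverse construction is extended to all docile spheres: each $\varphi\in\DD$ gives a Zoll metric $g_\varphi$ on $S$, with geodesics of length $2\pi$. We call a Zoll metric \textit{docile} if it is isometric to a multiple of some $g_\varphi$. This class includes all Zoll metrics near the round one, and all Zoll surfaces of revolution with $K\geq0$ (Proposition \ref{revolution}).

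What this construction leaves to be understood is the space $\DD$, which is defined by two nonlinear conditions. It is easy to deform an involution, and it is easy to deform a Lagrangian graph, but one has to do both at once. In Section \ref{section:transport} we obtain a global description.

\begin{theorem}\label{param}
For every area form $\alpha$ on $S$ there is exactly one $\varphi_\alpha\in\DD$ with $\varphi_\alpha^*\alpha=-\alpha$. The map $\alpha\mapsto\varphi_\alpha$ is continuous and onto, and $\DD$ admits an $O(3)$-equivariant deformation retraction to $A$.
\end{theorem}

One consequence is a way of producing Zoll metrics which needs neither a symmetry nor a small parameter.

\begin{theorem}\label{canonical}
To each Riemannian metric $h$ on $S^2$ one can assign a Zoll metric $Z(h)$ conformal to $h$, with geodesics of length $2\pi$, in such a way that:
\begin{enumerate}
\item $Z(\psi^*h)=\psi^*Z(h)$ for every diffeomorphism $\psi$;
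\item $Z$ is continuous on each conformal class, and $Z(h)=h$ if $h$ has curvature $1$;
\item the image of $Z$ is the set of docile Zoll metrics with geodesics of length $2\pi$.
\end{enumerate}
\end{theorem}

The other consequence is our main result on the question above.

\begin{theorem}\label{main}
Every docile Zoll metric is joined to the round metric by a smooth path of docile Zoll metrics.
\end{theorem}

To our knowledge, a Zoll deformation to the round metric was previously available only near the round metric and for special families such as the surfaces of revolution. Theorems \ref{canonical} and \ref{main} are proved in Section \ref{section:discs}.

For a general Zoll metric we obtain less. Hind \cite{Hind} proved that Lagrangian spheres in $(X,\im\Upsilon)\cong T^*S^2$ are unique up to Hamiltonian isotopy, but such an isotopy may pass through complex tangencies, which twistor spheres never have. In Section \ref{section:positive} we show that they can be avoided.

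\begin{theorem}\label{positive}
Every positive sphere, and in particular the twistor sphere of every Zoll metric, is isotopic to $N_A$ through positive spheres.
\end{theorem}

Thus no invariant of twistor spheres as totally real Lagrangian surfaces can separate two Zoll metrics. We stress that Theorems \ref{main} and \ref{positive} fall short of the connectedness of the whole space of Zoll metrics. Not every twistor sphere is docile, and the construction of a metric breaks down for some positive spheres; see Section \ref{section:remarks}. The following would extend Theorem \ref{main} to all convex Zoll surfaces.

\begin{conj}\label{conjecture}
Every Zoll metric of positive curvature is docile.
\end{conj}

Theorems \ref{param} and \ref{positive} rest on a common principle: a sphere which is Lagrangian for $\im\Upsilon$ becomes the unique solution of an elliptic equation once an auxiliary object is chosen, and the auxiliary objects form a convex set. For Theorem \ref{param} the object is an area form, and the equation is that of the reflector antenna, whose regularity theory is due to Wang, Guan--Wang and Loeper (\cite{Wang}, \cite{GW}, \cite{Loeper}). The view of optimal maps as special Lagrangian graphs is developed by Kim, McCann and Warren in \cite{KMW}. For Theorem \ref{positive} the object is an almost complex structure. Making a Lagrangian surface pseudo-holomorphic goes back to Eliashberg and Polterovich \cite{EP}. Following a sphere of negative square along a path of almost complex structures is the method of Abreu and McDuff \cite{AM}, which Li and Wu \cite{LW} applied to Lagrangian spheres and projective planes.

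\section{Geometry of the quadric}\label{section:quadric}

The form $\Upsilon$ is invariant under the diagonal action of the M\"obius group, so it is a nowhere vanishing holomorphic $2$-form on all of $X$. Anticonformal maps of $S$ also preserve $\im\Upsilon$, and $\rho^*\Upsilon=-\Upsilon$.

\subsection{The cotangent model}

Identify $S$ with the unit sphere in $\RR^3$ by stereographic projection. The round metric is $g_0=4|dz|^2/(1+|z|^2)^2$, its area form is denoted by $\alpha_0$, and $A(z)=-1/\bar z$. Area forms are always positive for the complex orientation. Substituting $w=A(z)$ gives $\Upsilon|_{N_A}=\alpha_0$.

Let
$$\ell(x,y)=\log|x-y|,$$
where $|x-y|$ is the distance in $\RR^3$, and let $d_1\ell$ be the differential in the first variable, regarded as a $1$-form on $X$. In coordinates, $\ell$ differs from $\log|z-w|$ by a function of $z$ plus a function of $w$. Hence
\begin{equation}\label{primitive}
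d(d_1\ell)=-\re\frac{dz\wedge dw}{(z-w)^2}=-\frac12\im\Upsilon .
\end{equation}
The gradient of $\ell(\cdot,y)$ at $x$ is
$$-\frac{y-(x\cdot y)x}{2(1-x\cdot y)},$$
a constant multiple of the stereographic projection of $y$ from $x$. Therefore
\begin{equation}\label{twist}
y\mapsto d_1\ell(x,y)\ \text{ is a diffeomorphism }\ S\setminus\{x\}\to T_x^*S .
\end{equation}
This identifies $X$ with $T^*S$ and $N_A$ with the zero section. In particular $H_2(X;\ZZ)=\ZZ[N_A]$, with $[N_A]^2=-2$ and $\int_{N_A}\Upsilon=4\pi$.

A diffeomorphism $T$ of $S$ without fixed points reverses orientation. Its graph is therefore totally real, which means that $\Upsilon$ vanishes nowhere on it. So $N_\varphi$ is indeed a docile sphere for each $\varphi\in\DD$.

\subsection{The hyperk\"ahler model}\label{section:EH}

The surface $X$ is the affine quadric $\{\xi_1^2+\xi_2^2+\xi_3^2=1\}\subset\CC^3$, with $\rho(\xi)=-\xi$ and $N_A$ the real locus. It carries the Eguchi--Hanson metric (\cite{EH}, \cite{Kronheimer}, \cite{Stenzel}), of which we need the following properties. Its K\"ahler form $\sigma$ is $\rho$-invariant and vanishes on $N_A$. The triple $(\sigma,\re\Upsilon,\im\Upsilon)$ is hyperk\"ahler. If $J_0$ is the complex structure with K\"ahler form $\re\Upsilon$, then $(X,J_0)$ is the minimal resolution of $\CC^2/\{\pm1\}$, with exceptional curve $N_A$.

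The squared norm on $\CC^2$ defines a proper function $\chi:X\to[0,\infty)$, which is strictly $J_0$-plurisubharmonic away from $N_A$.

\section{Docile spheres and optimal transport}\label{section:transport}

In this section we prove Theorem \ref{param}. The first step is to see that a Lagrangian graph in $X$ automatically solves a transport problem.

\subsection{Uniqueness}

\begin{lemma}\label{potential}
Let $T$ be a $C^2$ diffeomorphism of $S$ without fixed points whose graph is Lagrangian. Then there are functions $u,v$ on $S$ such that $du(x)=d_1\ell(x,Tx)$ and
$$\ell(x,y)\leq u(x)+v(y)\quad\text{on } X,$$
with equality exactly when $y=Tx$.
\end{lemma}

\begin{proof}
By \eqref{primitive} the $1$-form $x\mapsto d_1\ell(x,Tx)$ is closed, so it equals $du$ for some $u$. Define $v$ by $v(Tx)=\ell(x,Tx)-u(x)$. The function $\ell(x,y)-u(x)-v(y)$ vanishes on the graph of $T$. It tends to $-\infty$ along $\Delta$, so it attains its maximum on $X$. At a maximum point $(x,y)$ we have $d_1\ell(x,y)=du(x)=d_1\ell(x,Tx)$, and hence $y=Tx$ by \eqref{twist}.
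\end{proof}

\begin{cor}\label{unique}
Given an area form $\alpha$, there is at most one $T$ as in Lemma \ref{potential} with $T^*\alpha=-\alpha$. If there is one, it is an involution.
\end{cor}

\begin{proof}
Let $T$ and $T'$ be two such maps, and let $u,v$ be the functions for $T$. Both maps preserve the measure $\alpha$, so
$$\int\ell(x,T'x)\,\alpha\leq\int u\,\alpha+\int v\,\alpha=\int\ell(x,Tx)\,\alpha .$$
Exchanging $T$ and $T'$ shows that equality holds. Then $T'=T$ by the equality case of Lemma \ref{potential}.

The graph of $T^{-1}$ is the image under $\rho$ of the graph of $T$, so it is Lagrangian as well. Taking $T'=T^{-1}$ gives the last assertion.
\end{proof}

\subsection{Existence}

The cost $-\ell$ is that of the reflector antenna problem \cite{Wang}. We use the following regularity theorem for it.

\begin{theorem}[\cite{GW}, \cite{Loeper}]\label{reflector}
Let $\alpha$ and $\beta$ be smooth area forms on $S$ with the same integral. The optimal transport map $T$ from $\alpha$ to $\beta$ for the cost $-\log|x-y|$ is a smooth diffeomorphism without fixed points, and there is a smooth function $u$ with $du(x)=d_1\ell(x,Tx)$.
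\end{theorem}

Take $\beta=\alpha$. Then $T^*\alpha=-\alpha$, and the graph of $T$ is Lagrangian by \eqref{primitive}. By Corollary \ref{unique}, $T$ is the only element of $\DD$ which reverses $\alpha$. We denote it by $\varphi_\alpha$. Uniqueness also gives
\begin{equation}\label{equivariance}
\varphi_{m_*\alpha}=m\circ\varphi_\alpha\circ m^{-1}
\end{equation}
for every conformal or anticonformal map $m$, where $\alpha$ is pushed forward as a measure.

\begin{lemma}\label{continuity}
The map $\alpha\mapsto\varphi_\alpha$ is continuous, and takes smooth paths to smooth paths.
\end{lemma}

\begin{proof}
Fix $k\geq1$ and $0<\gamma<1$. For $u\in C^{k+2,\gamma}(S)/\RR$, use \eqref{twist} to define $T_u:S\to S$ by
\begin{equation}\label{Tu}
d_1\ell(x,T_ux)=du(x).
\end{equation}
This map has no fixed points, so it has degree $-1$. Thus
$$\Phi(u,\alpha)=T_u^*\alpha+\alpha$$
is a $C^{k,\gamma}$ form with integral zero. The map $\Phi$ has any prescribed finite order of differentiability, provided $\alpha$ is taken in $C^r$ with $r$ large.

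We compute $D_u\Phi$ at a point where $T=T_u=\varphi_\alpha$. Differentiating \eqref{Tu} in $x$ gives
$$\ell_{xy}\,dT=u_{xx}-\ell_{xx}=:W .$$
Here $W$ is the Hessian of $u-\ell(\cdot,Tx)$ at $x$, which is a minimum point by Lemma \ref{potential}. Both $\ell_{xy}$ and $dT$ are invertible, so $W$ is positive definite. A variation $\dot u$ changes $T$ by $\ell_{xy}^{-1}d\dot u=dT(\eta)$, where $\eta=W^{-1}d\dot u$. Hence
$$D_u\Phi(\dot u)=L_\eta(T^*\alpha)=-\operatorname{div}_\alpha(W^{-1}d\dot u)\,\alpha .$$
This is an elliptic operator in divergence form, and so an isomorphism from $C^{k+2,\gamma}(S)/\RR$ onto the $C^{k,\gamma}$ forms of integral zero.

For $\alpha'$ near $\alpha$, the implicit function theorem gives a solution of $\Phi(u',\alpha')=0$ near $u$, depending differentiably on $\alpha'$. The map $T_{u'}$ is a $C^2$ diffeomorphism with Lagrangian graph, so it is $\varphi_{\alpha'}$ by Corollary \ref{unique}. As $k$ and the order of differentiability were arbitrary, the lemma follows.
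\end{proof}

\subsection{Proof of Theorem \ref{param}}

Existence, uniqueness and continuity of $\varphi_\alpha$ have been shown. Given $\varphi\in\DD$, consider
\begin{equation}\label{path}
\alpha_t=\alpha_0-t\,\varphi^*\alpha_0,\qquad \varphi_t=\varphi_{\alpha_t},\qquad 0\leq t\leq1 .
\end{equation}
Each $\alpha_t$ is an area form, because $\varphi$ reverses orientation. Since $\varphi$ is an involution, $\varphi^*\alpha_1=-\alpha_1$. Thus $\varphi_1=\varphi$, which proves surjectivity. Likewise $\varphi_0=A$, and the path is constant if $\varphi=A$.

By Lemma \ref{continuity}, $\varphi_t$ is continuous in $(\varphi,t)$ and smooth in $t$. By \eqref{equivariance} it is $O(3)$-equivariant in $\varphi$. This is the required retraction. \qed

\section{Holomorphic discs and Zoll metrics}\label{section:discs}

The existence of the metric $g_\varphi$ is due to LeBrun and Mason \cite{LM2}. We need to know how it depends on $\varphi$, so we go through the construction in a form which makes this visible.

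\subsection{The discs}

Let $D\subset\CC$ be the closed unit disc. For $\varphi\in\DD$, let $P_\varphi$ be the set of smooth embeddings $f:D\to S$, holomorphic in the interior, such that
\begin{equation}\label{boundary}
f(-\zeta)=\varphi(f(\zeta))\quad\text{for }|\zeta|=1 .
\end{equation}
The circle acts freely on $P_\varphi$ by rotating $D$. The map
$$\hat f(\zeta)=(f(\zeta),f(-\zeta))$$
is a holomorphic disc in $S\times S$ with boundary on $N_\varphi$. It satisfies $\hat f(-\zeta)=\rho(\hat f(\zeta))$, and it meets $\Delta$ only at $\zeta=0$.

The involution $\varphi$ preserves the Jordan curve $f(\partial D)$ together with its orientation, and reverses the orientation of $S$. So it exchanges the two sides of this curve.

\subsubsection{Regularity}

\begin{lemma}\label{regular}
For $f\in P_\varphi$ the disc $\hat f$ is Fredholm regular. The solutions $\xi$ of the linearization of \eqref{boundary} form a space of dimension $3$. The map $\xi\mapsto\xi(0)\in T_{f(0)}S$ is onto, and its kernel is spanned by the infinitesimal rotation.
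\end{lemma}

\begin{proof}
Write sections of $\hat f^*T(S\times S)$ as $(p(\zeta)f'(\zeta),\,q(\zeta)f'(-\zeta))$. The tangent bundle of the disc is $\{q=-p\}$, and $n=p+q$ trivializes the normal bundle.

On $\partial D$ put $\tau(\zeta)=i\zeta f'(\zeta)$. By \eqref{boundary}, $d\varphi(\tau(\zeta))=\tau(-\zeta)$. As $\varphi$ reverses orientation, $d\varphi(i\tau(\zeta))=m(\zeta)\tau(-\zeta)$ with $\im m<0$. So $TN_\varphi$ is spanned by
$$(p,q)=i\zeta\,(1,-1)\quad\text{and}\quad (p,q)=i\zeta\,(i,-m).$$
The boundary conditions in the tangent and normal bundles are therefore $p\in i\zeta\,\RR$ and $n\in i\zeta(i-m)\RR$. Since $\im(i-m)>0$, both have Maslov index $2$. Both problems are thus regular (\cite[Appendix C]{MS}), and so is $\hat f$.

There is a nowhere vanishing holomorphic function $E$ on $D$ with $E\in(i-m)\RR$ on $\partial D$, unique up to a real factor. The solutions of the tangent and normal problems are
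$$p=b+ir\zeta-\bar b\zeta^2,\qquad n=E\cdot(b'+ir'\zeta-\bar b'\zeta^2),$$
with $b,b'\in\CC$ and $r,r'\in\RR$.

The symmetry $\rho$ acts on solutions by $(p,q)(\zeta)\mapsto(q,p)(-\zeta)$, and the linearized solutions of \eqref{boundary} are the invariant ones. The normal boundary condition is preserved by $\zeta\mapsto-\zeta$, so $E$ is even. The invariant tangent solutions are those with $b=0$, namely the rotations. The invariant normal solutions are those with $r'=0$, and by averaging each of them lifts to an invariant solution. Finally, an invariant solution has $2p(0)=n(0)=E(0)b'$.
\end{proof}

\subsubsection{Compactness}

\begin{lemma}\label{compact}
If $\varphi_j\to\varphi$ in $\DD$ and $f_j\in P_{\varphi_j}$, then a subsequence of $f_j$ converges in $C^\infty(D)$ to an element of $P_\varphi$.
\end{lemma}

\begin{proof}
Let $\beta_j=\alpha_0-\varphi_j^*\alpha_0$, an area form with integral $8\pi$. The sphere $N_{\varphi_j}$ is Lagrangian for the K\"ahler form $\beta_j\oplus\beta_j$, and these data converge. The disc $\hat f_j$ has area $8\pi$, since $f_j(D)$ and its image under $\varphi_j$ have equal area and fill up $S$.

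As $N_\varphi$ is simply connected, every nonconstant holomorphic sphere, and every nonconstant holomorphic disc with boundary on $N_\varphi$, has area a positive multiple of $8\pi$. So a Gromov limit (\cite{Frauenfelder}) has exactly one nonconstant component. The loops $\hat f_j(\partial D)$ are $\rho$-invariant and stay away from $\Delta$, so they do not shrink to a point, and this component is a disc. Hence, along a subsequence, $\hat f_j\circ\psi_j$ converges in $C^\infty(D)$ for some automorphisms $\psi_j$ of $D$. The points $\psi_j^{-1}(0)$ are mapped to $\Delta$, so they stay away from $\partial D$. Thus $\psi_j$ subconverges, and we may assume $f_j\to f$.

The limit $f$ is nonconstant and satisfies \eqref{boundary}. It is injective in the interior by Hurwitz's theorem. Put $U=f(\operatorname{int}D)$. Then
\begin{equation}\label{disjoint}
U\cap\varphi(U)=\emptyset,
\end{equation}
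since an intersection would persist for large $j$.

It remains to see that $f$ is an embedding up to the boundary. Let $|\zeta_0|=1$ and $y=f(\zeta_0)$. By unique continuation at a totally real boundary (\cite{Lazzarini}), $\hat f-\hat f(\zeta_0)$ vanishes to some finite order $k\geq1$ at $\zeta_0$. By \eqref{boundary} its two components vanish to the same order. So for each $\epsilon>0$, the image under $f$ of a neighborhood of $\zeta_0$ in $\operatorname{int}D$ covers a small sector of angle $k\pi-\epsilon$ with vertex $y$. The same statement at $-\zeta_0$ shows that $\varphi(U)$ contains a small sector with vertex $y$ and some positive angle.

Comparing with \eqref{disjoint}, we find $k=1$. For the same reason $y\notin U$. If $y$ had a second preimage on $\partial D$, then $U$ would contain two disjoint sectors of angle $\pi-\epsilon$ at $y$ for every $\epsilon$, again contradicting \eqref{disjoint}.
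\end{proof}

\begin{prop}\label{family}
For each $\varphi\in\DD$ and $x\in S$ there is an $f\in P_\varphi$ with $f(0)=x$, unique up to rotation. Up to rotation it depends smoothly on $x$, continuously on $\varphi$, and smoothly on the parameter of a smooth path in $\DD$.
\end{prop}

\begin{proof}
If $f\in P_A$, the formula $f=A\circ f\circ A$ extends $f$ to a holomorphic bijection of $S$ commuting with $A$, that is, to a rotation. So $P_A=SO(3)$, and existence and uniqueness hold for $A$.

In general, use the path \eqref{path}. By Lemmas \ref{regular} and \ref{compact}, the union of the spaces $P_{\varphi_t}/S^1$ is a compact manifold, and $(t,f)\mapsto(t,f(0))$ is a local diffeomorphism from it to $[0,1]\times S$. This map is a covering, and it has one sheet over $t=0$. Hence it is a diffeomorphism. The dependence on $x$ and $\varphi$ follows from uniqueness, Lemma \ref{regular} and the implicit function theorem.
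\end{proof}

\subsection{The metric}

By Proposition \ref{family}, the vectors $v=\frac12f'(0)$, for $f\in P_\varphi$ with $f(0)=x$, form a circle centered at the origin of $T_xS$. Let $g_\varphi$ be the conformal metric with these unit circles. Then $P_\varphi$ is identified with the unit tangent bundle of $g_\varphi$, and $g_A=g_0$. The metric depends continuously on $\varphi$, and smoothly along smooth paths. Moreover
\begin{equation}\label{natural}
g_{m\varphi m^{-1}}=m_*g_\varphi
\end{equation}
for conformal and anticonformal $m$. To see this, replace $f(\zeta)$ by $m(f(\zeta))$ or by $m(f(\bar\zeta))$, respectively.

\begin{prop}\label{zoll}
The metric $g_\varphi$ is Zoll, and its geodesics have length $2\pi$.
\end{prop}

\begin{proof}
For $0<|\zeta|\leq1$ define $e_\zeta:P_\varphi\to X$ by $e_\zeta(f)=\hat f(\zeta)$. Fix two tangent vectors $Y_1,Y_2$ at a point of $P_\varphi$, and let
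$$\kappa(\zeta)=e_\zeta^*\Upsilon(Y_1,Y_2).$$
This function is holomorphic on the punctured disc. It is odd because $\rho^*\Upsilon=-\Upsilon$, and it is real on $\partial D$ because $N_\varphi$ is Lagrangian.

In a local coordinate, $f(\zeta)=x+2v\zeta+O(\zeta^2)$. With $z=f(\zeta)$ and $w=f(-\zeta)$,
$$z-w=4v\zeta+O(\zeta^3),\qquad dz\wedge dw=-4\zeta\,dx\wedge dv+O(\zeta^3).$$
Let $\vartheta=dx/v$, a globally defined complex $1$-form on $P_\varphi$. Then $d\vartheta=dx\wedge dv/v^2$, so $\kappa$ has at most a simple pole at $0$, with residue $c=-\frac i2\,d\vartheta(Y_1,Y_2)$. The function $\kappa-c\zeta^{-1}-\bar c\zeta$ is holomorphic, odd, and real on $\partial D$, hence zero. Setting $\zeta=-i$, we obtain
\begin{equation}\label{key}
e_{-i}^*\Upsilon=d\theta,\qquad \theta=\re\vartheta=g_\varphi(v,\cdot).
\end{equation}

Now $\theta$ is the contact form whose Reeb flow is the geodesic flow, and $d\theta$ has rank $2$ everywhere. By \eqref{key}, $e_{-i}:P_\varphi\to N_\varphi$ is a submersion whose fibers are tangent to this flow. It is a fiber bundle, with connected fibers since $N_\varphi$ is simply connected. So the fibers are closed orbits, and by Stokes' theorem they have a common length $L$. The total space is $\RR P^3$, so the Euler number is $\pm2$. Hence $2L=|\int_{N_\varphi}\Upsilon|=4\pi$.

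Finally, $e_{-i}$ is injective on each unit circle, because $f$ is injective on $\partial D$. Thus an orbit meets each unit circle at most once, and the geodesics are simple.
\end{proof}

\begin{remark}
The quotients of the discs $\hat f$ by $\rho$ are the holomorphic discs of \cite{LM2}. There, as here, the conformal structure comes from $\Delta$, and a geodesic consists of the discs whose boundaries pass through a given point. So $g_\varphi$ is the metric of LeBrun and Mason.
\end{remark}

\subsection{Proof of Theorems \ref{canonical} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{canonical}]
Identify $(S^2,h)$ conformally with $S$, let $\alpha$ be the area form of $h$, and put $Z(h)=g_{\varphi_\alpha}$. This is a Zoll metric by Proposition \ref{zoll}. By \eqref{equivariance} and \eqref{natural} it does not depend on the identification, which gives (1). Statement (2) follows from Lemma \ref{continuity}, Proposition \ref{family} and $g_A=g_0$. Statement (3) follows from (1) and the surjectivity in Theorem \ref{param}.
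\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After rescaling, the metric is $\psi^*g_\varphi$ for some $\varphi\in\DD$ and some diffeomorphism $\psi$. By \eqref{natural} we may assume that $\psi$ preserves orientation, and then it is isotopic to the identity (\cite{Smale}). So it suffices to treat $g_\varphi$. With $\varphi_t$ as in \eqref{path}, the metrics $g_{\varphi_t}$ form a smooth path of docile Zoll metrics from $g_0$ to $g_\varphi$.
\end{proof}

\begin{remark}
The path $g_{\varphi_t}$ is invariant under every element of $O(3)$ which commutes with $\varphi$. It also depends continuously on $\varphi$, so any continuous family in $\DD$ gives a family of Zoll metrics which contracts to $g_0$.
\end{remark}

\section{Uniqueness of positive spheres}\label{section:positive}

In this section we drop docility and prove Theorem \ref{positive}. We work with the metric of Section \ref{section:EH}.

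\subsection{Positive spheres as pseudo-holomorphic curves}

Let $\mathcal F$ be the vector space of compactly supported functions $a$ on $X$ with $a\circ\rho=-a$. For $a\in\mathcal F$, let $J_a$ be the orthogonal almost complex structure with fundamental form
$$\frac{\re\Upsilon+a\sigma}{\sqrt{1+a^2}} .$$
It is tamed by $\re\Upsilon$, it agrees with $J_0$ outside a compact set, and $\rho$ is $J_a$-antiholomorphic. An oriented $2$-plane is $J_a$-complex if and only if, on that plane,
\begin{equation}\label{complex}
\im\Upsilon=0,\qquad \sigma-a\re\Upsilon=0,\qquad \re\Upsilon>0 .
\end{equation}

\begin{lemma}\label{exists-a}
A positive sphere $N$, oriented by $\re\Upsilon$, represents $[N_A]$ and is $J_a$-holomorphic for some $a\in\mathcal F$.
\end{lemma}

\begin{proof}
Being Lagrangian, $N$ has square $-2$, so $[N]=\pm[N_A]$. The sign is $+$ because $\int_N\re\Upsilon>0$. The function $\sigma|_N/\re\Upsilon|_N$ is odd under $\rho$. Extend it to an element $a$ of $\mathcal F$, and apply \eqref{complex}.
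\end{proof}

\begin{lemma}\label{closed}
Let $a\in\mathcal F$. For each $t$ there is at most one $J_{ta}$-holomorphic sphere in the class $[N_A]$, and it is a positive sphere. The set of $t\in[0,1]$ for which it exists is closed.
\end{lemma}

\begin{proof}
The class is primitive, $c_1=0$ and $[N_A]^2=-2$. So such a sphere is embedded by the adjunction formula, and unique by positivity of intersections (\cite{MS}). Its image under $\rho$, with the opposite orientation, is $J_{ta}$-holomorphic and has $\re\Upsilon$-area $4\pi$. It therefore lies in the same class, and is the same sphere. Together with \eqref{complex} this shows that the sphere is positive.

Choose $R>0$ such that $a$ is supported in $\{\chi<R\}$. By the maximum principle all these spheres lie in the compact set $\{\chi\leq R\}$. No bubbling can occur, since $4\pi$ is the least positive period of $\re\Upsilon$. The last assertion now follows from Gromov compactness.
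\end{proof}

A sphere of square $-2$ has negative index, and disappears under a general perturbation of the almost complex structure. Here this is prevented by the closed form $\im\Upsilon$ and the symmetry $\rho$.

\begin{lemma}\label{open}
A positive sphere $N$ which is $J_{t_0a}$-holomorphic extends to a smooth family of $J_{ta}$-holomorphic spheres for $t$ near $t_0$.
\end{lemma}

\begin{proof}
Take a Weinstein neighborhood of $N$ for $\im\Upsilon$ in which $\rho$ acts as the negative of the cotangent lift of $\rho|_N$. The usual construction gives such a neighborhood when it is carried out with a $\rho$-invariant metric. If $k$ is a small function on $N$ which is odd under $\rho$, the graph $N_k$ of $dk$ is a positive sphere. By \eqref{complex} it is $J_{ta}$-holomorphic exactly when the odd function
$$Q(k,t)=\frac{\sigma|_{N_k}}{\re\Upsilon|_{N_k}}-ta|_{N_k}$$
vanishes. We regard $Q(k,t)$ as a function on $N$.

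Let $L$ be the linearization in $k$ at $(0,t_0)$. Since $Q(0,t_0)=0$, it may be computed using the normal vector field $Y$ with $(\iota_Y\im\Upsilon)|_N=\pm dk$. Writing $b=t_0a$, we get on $N$
$$(Lk)\re\Upsilon=d\big(\iota_Y(\sigma-b\re\Upsilon)\big)+db\wedge\iota_Y\re\Upsilon-(Yb)\re\Upsilon .$$
The forms $\im\Upsilon$ and $(\sigma-b\re\Upsilon)/\sqrt{1+b^2}$ are, up to sign, the real and imaginary parts of a $(2,0)$-form for $J_b$. As $N$ is $J_b$-holomorphic,
$$\iota_Y(\sigma-b\re\Upsilon)|_N=\pm\sqrt{1+b^2}\,*dk .$$
Hence $Lk=c\,(\Delta_Nk+Vk)$ for a nowhere vanishing function $c$ and a vector field $V$, and $L$ commutes with $\rho^*$.

By the strong maximum principle the kernel of $L$ consists of the constants, so $L$ is injective on odd functions. On odd functions it also has index zero, because $c^{-1}L$ is a compact perturbation of $\Delta_N$. So $L:C^{2,\gamma}_{odd}\to C^{0,\gamma}_{odd}$ is an isomorphism. The implicit function theorem and elliptic regularity finish the proof.
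\end{proof}

\subsection{Proof of Theorem \ref{positive}}

Given $N$, choose $a$ as in Lemma \ref{exists-a}. The set of $t\in[0,1]$ for which $[N_A]$ is represented by a $J_{ta}$-holomorphic sphere contains $1$. It is closed by Lemma \ref{closed} and open by Lemma \ref{open}, so it is all of $[0,1]$. By uniqueness the spheres fit together into a smooth isotopy of positive spheres, which begins at $N_A$ and ends at $N$. \qed

\section{Some remarks on docility}\label{section:remarks}

We close by comparing the three classes of spheres (docile, twistor and positive) in the rotationally symmetric case, where everything can be computed. Twistor surfaces with this symmetry are also discussed in \cite{LM1} and \cite{LM2}.

\subsection{Surfaces of revolution}

The Zoll surfaces of revolution with geodesics of length $2\pi$ are
\begin{equation}\label{rev}
(1+h(\cos r))^2dr^2+\sin^2r\,d\phi^2,
\end{equation}
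where $h:[-1,1]\to(-1,1)$ is odd and $h(1)=0$ (\cite[Chapter 4]{Besse}).

The function $c=(w+z)/(w-z)$ restricts on $N_A$ to the height function, and $\Upsilon=\frac i2\,dc\wedge d\log(zw)$. For an even function $F$ on $[-1,1]$ put
$$N^F=\{(e^{F(c)}z,\,e^{F(c)}w)\mid(z,w)\in N_A\}.$$
The form $\Upsilon|_{N^F}$ pulls back to $\Upsilon|_{N_A}$, so $N^F$ is a positive sphere. On it, $\log|z|=F(c)-\operatorname{artanh}c$. Hence $N^F$ is docile if and only if
\begin{equation}\label{docile-F}
|F'(c)|<\frac1{1-c^2}\quad\text{for }|c|<1 .
\end{equation}

Let $f_0(\zeta)=(\zeta+x)/(1-x\zeta)\in P_A$, where $x=\tan(r/2)$. Along $\hat f_0$ we have $c=-\frac12\sin r\,(\zeta+\zeta^{-1})$. Let $G$ be the even holomorphic function with $\re G(e^{i\psi})=F(\sin r\cos\psi)$ and $G(0)\in\RR$, and put $f=e^Gf_0$. Then $\hat f$ has boundary on $N^F$, and
\begin{equation}\label{center}
f(0)=e^{M(\sin r)}\tan\frac r2,\qquad M(s)=\frac1{2\pi}\int_0^{2\pi}F(s\cos\psi)\,d\psi .
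\end{equation}
If \eqref{docile-F} holds, then $f$ is an embedding: replace $F$ by $tF$, and note that this property is open in $t$, and closed by Lemma \ref{compact}. Since $f'(0)=e^{M(\sin r)}f_0'(0)$, the metric of $N^F$ is then \eqref{rev} with
\begin{equation}\label{h}
h(\cos r)=\sin r\cos r\,M'(\sin r).
\end{equation}

\begin{prop}\label{revolution}
A Zoll surface of revolution with $K\geq0$ is docile.
\end{prop}

\begin{proof}
Given $h$, equation \eqref{h} determines, up to a constant, a function $M(s)$ which is smooth in $s^2\in[0,1]$. Put $B=M''+M'/s$. Abel inversion in \eqref{center} gives a smooth even $F$, with
$$F'(c)=\int_0^c\frac{B(s)\,s\,ds}{\sqrt{c^2-s^2}}\qquad(0\leq c\leq1).$$
With $y=\cos r$, the curvature of \eqref{rev} is
$$K=\frac{1+h-yh'}{(1+h)^3}=\frac{1+y^3B(\sin r)}{(1+h)^3}.$$
Using $K\geq0$ at both $y$ and $-y$, we find $|B(s)|\leq(1-s^2)^{-3/2}$. Therefore
$$|F'(c)|\leq\int_0^c\frac{s\,ds}{(1-s^2)^{3/2}\sqrt{c^2-s^2}}=\frac c{1-c^2},$$
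and \eqref{docile-F} holds.
\end{proof}

This is our evidence for Conjecture \ref{conjecture}.

\subsection{What remains open}

Inserting \eqref{docile-F} into \eqref{h} gives $|h(\cos r)|<2r/\pi$ for $0<r<\pi/2$. This is stronger than the condition $|h|<1$ in \eqref{rev}, so there are Zoll surfaces of revolution for which $N^F$ is not docile.

In the other direction, $N^F$ is positive for every $F$. Once the function in \eqref{h} takes a value below $-1$, the center \eqref{center} is no longer monotone in $r$. The discs are then not parametrized by their centers, and the construction of Section \ref{section:discs} gives no metric.

So the isotopy of Theorem \ref{positive} need not be a path of twistor spheres. By Theorem \ref{main}, the connectedness of the space of all Zoll metrics is equivalent to the statement that every Zoll metric can be deformed, through Zoll metrics, to a docile one.

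\end{document}
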